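\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bb}{\mathbf b}
\newcommand{\bB}{\mathbf B}
\newcommand{\ii}{\mathrm i}
\newcommand{\ve}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Dom}{\operatorname{Dom}}
\begin{document}

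\title{Freidlin--Wentzell averaging principle for Hamiltonian systems with fractional noise via rough paths
\footnote{2020 \textit{Mathematics Subject Classification}. Primary 60L90; Secondary 60G22, 70K65, 60F17.}
\footnote{\textit{Key words and phrases}. Averaging principle, diffusion on a graph, gluing condition, fractional Brownian motion, rough path theory.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the Freidlin--Wentzell averaging principle for a planar Hamiltonian system with saddle points, perturbed by fractional Brownian motion. The Hurst parameter is arbitrary in $(0,1)$ for additive noise and in $(1/4,1)$ for multiplicative divergence-free noise. Although the noise has memory, the slow motion converges in law to a Markov diffusion on the Reeb graph. The weights in its gluing conditions are the variances of the Melnikov integrals along the separatrices. The proof combines Khas'minski\u{\i}'s time discretization, carried out for rough differential equations, with a Nash inequality for a Markov chain hidden in the noise.
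\end{abstract}

\section{Introduction}

This paper concerns the averaging principle for random perturbations of Hamiltonian systems with one degree of freedom. Its classical form is the following.

Let $F$ be a smooth function on $\R^2$, let $v=\nabla^\perp F=(\partial_2F,-\partial_1F)$, and let $W$ be a planar Brownian motion. For small $\ve>0$, the solution of
\[
dX^\ve_t=\ve^{-1}v(X^\ve_t)\,dt+dW_t
\]
runs quickly along the level curves of $F$ and moves slowly across them. The slow variable is the connected component of the level set that contains $X^\ve_t$. These components form a graph, the Reeb graph of $F$. Freidlin and Wentzell \cite{fw93,fw94} proved that the slow variable converges to a diffusion on this graph. Inside an edge, its generator is found by averaging as in Khas'minski\u{\i} \cite{khas}. At a vertex that contains a saddle point the period of the fast motion diverges, and the behaviour of the limit is prescribed by a gluing condition.

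The theorem has been extended to degenerate noise \cite{fwe} and to flows on the torus \cite{dk}, and it has been proved again by analytic methods \cite{bvr,is}. Perturbations other than white noise are harder to treat. Borodin and Freidlin \cite{bf} considered rapidly mixing perturbations away from the saddle points. Yan \cite{yan} obtained the gluing conditions when the perturbation is driven by a fast ergodic diffusion. All these derivations of a gluing condition start from a Markov process.

The basic example of a noise with memory is fractional Brownian motion (fBM), and averaging for equations driven by it has developed rapidly. We mention \cite{hl1,ls} for Hurst parameter $H>1/2$, \cite{pix,ina} for the rough case, and the recent works \cite{yx,xu,rsde}. Hairer and Li \cite{hl2} discovered that fBM, multiplied by a function of an independent fast mixing Markov process, generates an ordinary diffusion. In these works the fast motion is random and mixing, and nothing like a separatrix occurs. To our knowledge, the Freidlin--Wentzell theorem was not known for any $H\ne1/2$.

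We prove it here for the equation
\begin{equation}\label{eq.main}
dX^\ve_t=\ve^{-1}v(X^\ve_t)\,dt+\ve^{\frac12-H}\sum_{i=1}^dV_i(X^\ve_t)\,dB^i_t+V_0(X^\ve_t)\,dt,\qquad X^\ve_0=x_0,
\end{equation}
where $B$ is a $d$-dimensional fBM and $V_1,\dots,V_d$ are divergence-free. The fast motion is deterministic and does not mix, and its frequency depends on the slow variable.

Our use of rough path estimates on time blocks follows Inahama \cite{ina}. There, time is cut into blocks and the slow variable is frozen on each block. The error is controlled by deterministic estimates for rough differential equations (RDEs), while probability is applied to the frozen system and to an independent Markovian noise. We use blocks on two scales. Long blocks give the generator inside the edges. The cut points are smoothed out in the manner of Kurtz \cite{ku}, and this removes the memory of the noise. Blocks of bounded length give the gluing conditions. Equation \eqref{eq.main} has no Markovian noise, so we split off from fBM a sequence of independent smooth kicks and treat the remainder as a given rough path. The resulting Markov chain almost preserves area. Nash's argument \cite{nash}, which is well known to be insensitive to incompressible drifts (see e.g.\ \cite{fkr}), then shows that the occupation densities of the limit do not jump across a separatrix. The idea that such a regularity property encodes the gluing conditions underlies the Dirichlet form approach of \cite{bvr}.

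The paper is arranged as follows. Section 2 contains the assumptions, the main theorem and examples. Section 3 localizes the problem and recalls what we need about RDEs. Section 4 treats test functions that are constant near the vertices, first deterministically and then probabilistically. Section 5 treats the occupation densities, and Section 6 completes the proof. Two appendices deal with an oscillatory integral and with the unperturbed flow.

We use the following notation.
\begin{itemize}
\item Vector fields act on functions as derivations, and $\ii=\sqrt{-1}$.
\item $\|\cdot\|_2$ is the norm of $L^2(\R^2)$, and $H^k$ denotes the Sobolev space of order $k$.
\item The letters $c,C$ denote positive constants that may change from line to line. They never depend on $\ve$ or on the length of a long block.
\item We put $c_H=\Gamma(2H+1)\sin(\pi H)$. For a scalar fBM and a step function or Schwartz function $k$,
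\begin{equation}\label{eq.spec}
\Var\int k\,dB=\frac{c_H}{2\pi}\int_\R|\hat k(\xi)|^2|\xi|^{1-2H}d\xi .
\end{equation}
\end{itemize}

\section{Assumptions and main result}

Let $B=(B^1,\dots,B^d)$ have independent components, each a standard two-sided fBM with Hurst parameter $H\in(0,1)$. The vector field $V_0$ is smooth, and $V_i=\nabla^\perp F_i$ for smooth functions $F_1,\dots,F_d$ on $\R^2$. Let $\phi_s$ be the flow of $v$, and put
\[
V_i^s(x)=D\phi_s(x)^{-1}V_i(\phi_sx),\qquad 0\le i\le d .
\]
We make three assumptions.

\medskip\noindent
{\bf (H1)} $F$ is smooth and tends to $\infty$ at infinity. It has finitely many critical points, all non-degenerate.

\medskip\noindent
{\bf (H2)} Either (a) $H>1/4$, or (b) $V_1,\dots,V_d$ are constant.

\medskip\noindent
{\bf (H3)} For every $x\in\R^2$, the vectors $V_i^s(x)-V_i(x)$ with $s\ge0$ and $1\le i\le d$ span $\R^2$.

\medskip
In case (a), \eqref{eq.main} is an RDE driven by the canonical geometric lift of $B$. In case (b) it is an ordinary integral equation. In both cases it has a unique solution up to a possible explosion time.

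We now describe the limit. Let $\G$ be the Reeb graph and $\pi\colon\R^2\to\G$ the projection. It is a finite graph with one unbounded edge, and each edge is parametrized by the value $h$ of $F$. A prime denotes $\partial_h$. A vertex is called \emph{extremal} if it is a local extremum of $F$. Otherwise it is a \emph{saddle vertex}, and its preimage consists of saddle points and separatrices.

An interior point of an edge is a periodic orbit. Let $P$ be its period, $\omega=2\pi/P$ its frequency, and $x$ a point on it. Expand $F_i(\phi_sx)=\sum_{l\in\mathbb Z}c_{i,l}e^{\ii l\omega s}$ and define
\begin{equation}\label{eq.A}
A=c_HP\sum_{i=1}^d\sum_{l\ne0}|c_{i,l}|^2|l\omega|^{3-2H},\qquad
\beta=\int_0^P(V_0F)(\phi_sx)\,ds .
\end{equation}
These do not depend on the choice of $x$. Inside the edges we set
\[
\cL g=\frac1P\Bigl(\frac12(Ag')'+\beta g'\Bigr).
\]
For a separatrix $(\gamma_s)_{s\in\R}$, define the variance of the Melnikov integral by
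\begin{equation}\label{eq.mel}
m(\gamma)=\Var\sum_{i=1}^d\int_{-\infty}^\infty(V_iF)(\gamma_s)\,dB^i_s .
\end{equation}
For an edge $e$ at a saddle vertex $O$, let $\alpha_e(O)$ be the sum of $m(\gamma)$ over the separatrices in $\pi^{-1}(O)$ that border the annulus $\pi^{-1}(e)$.

Let $\Dom(\cL)$ consist of the continuous functions $g$ on $\G$ that are $C^2$ inside the edges, for which $\cL g$ extends continuously to $\G$, and which satisfy the \emph{gluing condition}
\begin{equation}\label{eq.glue}
\sum_{e\sim O}\alpha_e(O)\,D_eg(O)=0\qquad\text{at every saddle vertex }O.
\end{equation}
Here $D_e$ is the derivative with respect to $|h-F(O)|$ along $e$.

By Proposition \ref{prop.coef}, $A$ is positive inside the edges, the saddle vertices are regular boundary points of the edges, and the extremal vertices are entrance points. We can therefore use the construction of diffusions on graphs in \cite{fw93} and \cite[Chapter 8, \S2]{fwbook}. It gives a continuous strong Markov process $Y$ with generator $\cL$, started at $\pi(x_0)$ and defined up to explosion.

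For $r$ greater than $F(x_0)$ and all critical values, let $\tau_r$ be the first time at which a path reaches the level $r$. The same references, with the localization theorem \cite[Theorem 4.6.1]{ek}, give uniqueness in the following form.

\medskip\noindent
{\bf (U)} Let $\tilde Y$ be a continuous process started at $\pi(x_0)$. If $g(\tilde Y_{t\wedge\tau_r})-\int_0^{t\wedge\tau_r}\cL g(\tilde Y_s)\,ds$ is a martingale for all $g\in\Dom(\cL)$, then $\tilde Y_{\cdot\wedge\tau_r}$ has the law of $Y_{\cdot\wedge\tau_r}$.

\begin{theorem}\label{thm.main}
Assume {\bf (H1)}--{\bf (H3)}, and let $x_0\in\R^2$ and $T>0$. Let $R$ be greater than $F(x_0)$ and all critical values of $F$. As $\ve\searrow0$, the process $\pi(X^\ve)$ stopped at the level $R$ converges in law in $C([0,T],\G)$ to $Y$ stopped at that level.

If $Y$ does not explode, then the probability that $X^\ve$ explodes before $T$ tends to zero, and $\pi(X^\ve)$ converges in law to $Y$.
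\end{theorem}

\begin{remark}
(1) For $H=1/2$ we have $A=\sum_i\int_0^P(V_iF)^2(\phi_sx)\,ds$, and we recover the limits of \cite{fw94,fwe}. In general, $A$ is $P$ times the Green--Kubo expression of \cite{hl2}, formally evaluated for the rotation of the orbit in place of a mixing process.

\noindent
(2) The starting point may be a critical point or lie on a separatrix. Heteroclinic connections are allowed.

\noindent
(3) The ratios of the weights in \eqref{eq.glue} depend on $H$. For instance, suppose that $F_i$ traces the same profile along two separatrices, $\lambda$ times faster along the second. By \eqref{eq.spec}, its contributions to $m$ are then in the ratio $1:\lambda^{2-2H}$. Stochastic Melnikov integrals have long been used to study noise-induced chaos; see \cite{fs}.

\noindent
(4) We do not treat noise fields with non-zero divergence, and we obtain no rate of convergence.
\end{remark}

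The two classical models satisfy our assumptions for every $H\in(0,1)$.

\begin{example}
Let $d=2$ and $V_i=\partial_i$, which is the equation of \cite{fw94} with $W$ replaced by fBM. Then {\bf (H3)} follows from {\bf (H1)}. Otherwise some covector $\xi\neq0$ satisfies $\xi D\phi_s(x)^{-1}=\xi$, and hence $\xi Dv(\phi_sx)=0$, for all $s\ge0$. This is impossible if the orbit is, or tends to, a non-degenerate critical point. If the orbit is periodic, then $\xi v(\phi_sx)$ is constant, hence zero. The orbit would lie on a line, which is also impossible.
\end{example}

\begin{example}
Consider the damped oscillator $\ddot q+U'(q)=-\ve\kappa\dot q+\sqrt\ve\,\dot B$ on the time scale $1/\ve$. Here $F=p^2/2+U(q)$ is assumed to satisfy {\bf (H1)}, $V_1=\partial_p$ and $V_0=-\kappa p\,\partial_p$. The covector $(a_s,b_s)=\xi D\phi_s^{-1}$ solves $\dot a=U''(q_s)b$ and $\dot b=-a$. If $b$ is constant, then $a=0$ and $U''(q_s)b=0$. The closure of $\{q_s\}_{s\ge0}$ contains a critical point of $U$, so $b=0$. Thus {\bf (H3)} holds.
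\end{example}

\section{Review of rough differential equations}

Put $\eta=\sqrt\ve$. By self-similarity, $(X^\ve_{\ve s})_{s\geq0}$ has the law of the solution of
\begin{equation}\label{eq.fast}
dx_s=v(x_s)\,ds+\eta\sum_{i=1}^dV_i(x_s)\,dB^i_s+\eta^2V_0(x_s)\,ds .
\end{equation}

We modify the coefficients outside $\{F\le R+3\}$, which does not affect the stopped process. We replace $v$ by $\nabla^\perp\hat F$, where $\hat F$ is a smooth function of $F$ that equals $F$ on this set and is constant near infinity. We multiply $V_0$, and in case (a) also $F_1,\dots,F_d$, by a cut-off function. From now on all vector fields are bounded with bounded derivatives, and $v,V_1,\dots,V_d$ are still divergence-free.

Let $\G'$ be the compact part of $\G$ at or below the level $R+1$, whose top point counts as a vertex. We let $\pi$ map $\{F\ge R+1\}$ to that point, and we set
\[
Y^\ve_t=\pi(x_{t/\eta^2})\in\G'.
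\]

In case (a) we fix $\alpha\in(1/4,H)$. A \emph{driver} $\bb$ is then a geometric $\alpha$-H\"older rough path, and $\|\bb\|_J$ is its homogeneous norm on an interval $J$. In case (b), a driver is a continuous path and $\|\bb\|_J$ is its oscillation on $J$. Scalar multiples of drivers are understood as dilations.

We recall two facts about the driver $\bB$ associated with $B$; see \cite[Chapter 15]{fv} for case (a). First, $\|\bB\|_J$ has Gaussian tails. Second, the drivers associated with mollifications of $B$ converge to $\bB$ in every $L^p$.

Fix $\ell>0$ and smooth paths $\psi_1,\dots,\psi_q\colon[0,\ell]\to\R^d$. Let $\Phi_t(\bb;\lambda,\mu,z,x)$ be the solution at time $t$, started at $x$, of
\[
dx=(v+\mu V_0)(x)\,dt+\sum_{i=1}^dV_i(x)\Bigl(\lambda\,db^i+\sum_{a=1}^qz_a\,d\psi^i_a\Bigr).
\]

\begin{proposition}\label{prop.rde}
For $t\le\ell$, $\|\bb\|_{[0,\ell]}\le1$ and $|\lambda|,|\mu|,|z|\le1$, the following hold.
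\begin{enumerate}
\item[\rm(i)] $\Phi_t$ is smooth in $(\lambda,\mu,z,x)$. The map and its derivatives are continuous in $\bb$, and each derivative of positive order is uniformly bounded.
\item[\rm(ii)] $x\mapsto\Phi_t$ is a diffeomorphism of $\R^2$, and its inverse also satisfies {\rm(i)}. Its Jacobian determinant is $1+O(\mu)$.
\end{enumerate}
\end{proposition}

In case (a) this is the standard theorem on flows of RDEs \cite[Chapter 11]{fv}, \cite[Chapter 8]{fh}, applied with the parameters appended to the state. In case (b), $x-\lambda\sum_iV_ib^i$ solves an ordinary differential equation. The assertion on the determinant is Liouville's formula for smooth drivers, and it extends by continuity.

\section{Slow motion away from the separatrices}

Let $\cD$ be the algebra of functions on $\G'$ that are smooth on each edge and constant near each vertex. It is dense in $C(\G')$. We identify $f\in\cD$ with the smooth function $f\circ\pi$, which is invariant under $\phi_s$.

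Throughout this section $f\in\cD$ is fixed. We choose finite unions $\cU,\cU'\subset\{F<R+1\}$ of closed annuli of periodic orbits, with $\operatorname{supp}\nabla f\subset\operatorname{int}\cU$ and $\cU\subset\operatorname{int}\cU'$. On each annulus of $\cU'$ we use action-angle coordinates $(\theta,I)$. In these coordinates
\[
\phi_s(\theta,I)=(\theta+\omega s,I),\qquad\partial_I=\omega\partial_h,\qquad
\nabla^\perp G=\partial_IG\,\partial_\theta-\partial_\theta G\,\partial_I ,
\]
and $\omega$ is bounded away from zero.

\subsection{Deterministic aspects}

Fix $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and $\int\chi=1$. Let $L\geq1$ be an integer and $\bb$ a driver on $[0,2L]$. Let $(x_s)$ solve \eqref{eq.fast} with driver $\bb$ and initial point $x$. We study the smoothed increment
\[
\Delta=-\frac1L\int\dot\chi(s/L)f(x_s)\,ds ,
\]
which equals $\int\chi(s/L)\,df(x_s)$ for smooth drivers. Put $N=1+\max_{0\le k<2L}\|\bb\|_{[k,k+1]}$.

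The next lemma compares the solution on a block with the frozen motion $\phi_sx$.

\begin{lemma}\label{lem.det}
There are $C,p\ge1$, depending on $f$, such that for all $\eta\in(0,1]$ and all $x,L,\bb$,
\begin{align}
\sup_{s\le2L}|f(x_s)-f(x)|&\le C\eta(LN)^p,\label{eq.osc}\\
|\Delta-\eta Q_1-\eta^2(Q_0+Q_2)|&\le C\eta^3(LN)^p.\label{eq.exp}
\end{align}
Here $Q_0=\int\chi(s/L)(V_0f)(\phi_sx)\,ds$. The functions $Q_1,Q_2$ are continuous in $(x,\bb)$, are bounded by $C(LN)^p$, and vanish for $x\notin\cU$. For smooth $b$ they are given by
\begin{equation}\label{eq.Q}
\begin{split}
Q_1&=\sum_i\int\chi(s/L)\,(V_i^sf)(x)\,\dot b^i_s\,ds,\\
Q_2&=\sum_{i,j}\iint_{0<s'<s}\chi(s/L)\,(V_j^{s'}V_i^sf)(x)\,\dot b^j_{s'}\dot b^i_s\,ds'ds .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $\eta(LN)^p$ is small, for a large $p$ to be chosen. Apply Proposition \ref{prop.rde} on $[k,k+1]$ to the driver $\bb/N$, with $\lambda=\eta N$ and $\mu=\eta^2$. It gives $|x_{k+t}-\phi_tx_k|\le C\eta N$ for $t\le1$. Since $\hat F$ is Lipschitz and conserved by $\phi$, we obtain
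\[
|\hat F(x_s)-\hat F(x)|\le C\eta LN,\qquad s\le2L.
\]
Hence, if $x\notin\cU$, the path does not meet $\operatorname{supp}\nabla f$ and $f(x_s)$ is constant. If $x\in\cU$, the path stays in $\cU'$ at a fixed distance from its boundary.

Let $x\in\cU$ and $y_s=\phi_{-s}x_s$, so that $f(x_s)=f(y_s)$. Then $y_{k+t}=\Theta_{k,t}(\eta,y_k)$, where
\[
\Theta_{k,t}(\eta,y)=\phi_{-k-t}\bigl(\Phi_t(\bb_{k+\cdot}/N;\eta N,\eta^2,0,\phi_ky)\bigr),\qquad\Theta_{k,t}(0,y)=y .
\]
On $\cU'$ the derivatives of $\phi_s$ grow polynomially in $|s|$, as the action-angle form shows. So the derivatives of $\Theta_{k,t}$ of orders one to four are bounded by $C(LN)^{p_0}$ for some $p_0$. In particular,
\[
|\partial_y\Theta_{k,t}-\mathrm{Id}|\le C\eta(LN)^{p_0}\le1/L .
\]
Differentiating the recursion $j$ times in $\eta$ gives
\[
\partial_\eta^jy_{k+t}=\partial_y\Theta_{k,t}\,\partial_\eta^jy_k+r_{k,j},
\]
where $r_{k,j}$ is a polynomial in the derivatives of $\Theta_{k,t}$ and the lower derivatives of $y_k$. There are at most $2L$ steps. By induction on $j$, therefore, $|\partial_\eta^jf(x_s)|\le C(LN)^p$ for $j=1,2,3$ if $p$ is large. The same bounds hold at all smaller values of $\eta$.

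Taylor's formula at $\eta=0$ gives \eqref{eq.osc} and \eqref{eq.exp}, with coefficients that are continuous in $(x,\bb)$. For smooth $b$ we have
\[
\dot y_s=\eta\sum_iV_i^s(y_s)\dot b^i_s+\eta^2V_0^s(y_s),
\]
and one iteration of this equation identifies the coefficients.

If $\eta(LN)^p$ is not small, both estimates hold trivially with $3p$ in place of $p$.
\end{proof}

\subsection{Probabilistic aspects}

We use the Mandelbrot--Van Ness representation
\[
B_s=C_H\int\bigl((s-u)_+^{H-1/2}-(-u)_+^{H-1/2}\bigr)\,dW_u ,
\]
and let $(\cF_s)$ be the augmented filtration of the increments of $W$.

\begin{lemma}\label{lem.cond}
Let $n\ge1$. There is an $\cF_0$-measurable $\Lambda\geq1$, with expectation independent of $L$, such that almost surely, for all $x$,
\begin{align*}
\bigl|\E[Q_1(x,\bB)\mid\cF_0]\bigr|&\le CL^{-n}\Lambda,\\
\bigl|Q_0+\E[Q_2(x,\bB)\mid\cF_0]-L\,\cL f(x)\bigr|&\le C(1+L^{2H-1}\Lambda).
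\end{align*}
\end{lemma}

\begin{proof}
We may take $x=(\theta,I)\in\cU$. By continuity in $x$, it is enough to consider a fixed $x$.

\emph{Step 1: reduction.} For $s\geq0$ write $\bar B_s=\E[B_s\mid\cF_0]$. The process $B-\bar B$ is centred and independent of $\cF_0$. The representation shows that $\bar B$ is $H$-self-similar and smooth on $(0,\infty)$, with $\|\partial^j\bar B_s\|_{L^2}=C_js^{H-j}$ for $j\geq1$. In particular, it is absolutely continuous on $[0,\infty)$. The variable
\[
\Lambda_0=L^{-H}\Bigl(\int_0^{2L}|\partial\bar B_s|\,ds+\sum_{j=1}^{n+2}L^j\sup_{[L,2L]}|\partial^j\bar B|\Bigr)
\]
has all moments, and its law does not depend on $L$. We take $\Lambda=1+\Lambda_0^2$.

Let $B^\delta_s=\int\varrho(u)B_{s+\delta u}\,du$, where $\varrho$ is a smooth probability density supported in $(0,1)$. By Lemma \ref{lem.det}, $Q_j(B^\delta)\to Q_j(\bB)$ in $L^1$ as $\delta\to0$. The expressions \eqref{eq.Q} are linear and quadratic in $b$, and they are continuous in $\dot b\in L^1$. Conditioning and letting $\delta\to0$, we get
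\begin{equation}\label{eq.split}
\E[Q_1\mid\cF_0]=Q_1(\bar B),\qquad
\E[Q_2\mid\cF_0]=Q_2(\bar B)-\E Q_2(\bar B)+\lim_{\delta\to0}\E Q_2(B^\delta),
\end{equation}
where $Q_j(\bar B)$ is defined by \eqref{eq.Q}.

Write $F_i=\sum_lc_{i,l}(I)e^{\ii l\theta}$. Since $V_i^s=\nabla^\perp(F_i\circ\phi_s)$, we have
\begin{align}
V_i^sf&=\sum_{l\ne0}f_{i,l}\,e^{\ii l(\theta+\omega s)},\qquad f_{i,l}=-\ii l\,c_{i,l}\,\partial_If,\nonumber\\
V_j^{s'}V_i^sf&=\sum_{l\ne0}\sum_m\bigl(a^{ji}_{lm}+(s-s')\tilde a^{ji}_{lm}\bigr)\,e^{\ii m(\theta+\omega s')+\ii l(\theta+\omega s)},\label{eq.four}
\end{align}
where
\[
a^{ji}_{lm}=\ii\bigl(l\,f_{i,l}\,\partial_Ic_{j,m}-m\,c_{j,m}\,\partial_If_{i,l}\bigr),\qquad
\tilde a^{ji}_{lm}=lm\,c_{j,m}f_{i,l}\,\partial_I\omega .
\]
All coefficients decay faster than any power of $|l|+|m|$, uniformly on $\cU$. So we may estimate term by term, with constants that grow polynomially in $l$ and $m$. The absence of the mode $l=0$ is essential.

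\emph{Step 2: the contribution of the past.} Integrating by parts $n+1$ times against $e^{\ii l\omega s}$ gives $|Q_1(\bar B)|\le CL^{H-n-1}\Lambda_0$. This is the first assertion.

For $Q_2(\bar B)$, fix $s'\le2L$ and let
\[
k(s)=\chi(s/L)\bigl(a+(s-s')\tilde a\bigr)\partial\bar B^i_s .
\]
Then $|k(s')|+|\dot k(s')|\le CL^{H-1}\Lambda_0$ and $|\ddot k|\le CL^{H-2}\Lambda_0$. Two integrations by parts give
\[
\Bigl|\int_{s'}^\infty k(s)e^{\ii l\omega s}ds\Bigr|\le CL^{H-1}\Lambda_0 .
\]
Integrating against $|\partial\bar B^j_{s'}|\,ds'$, we obtain $|Q_2(\bar B)|\le CL^{2H-1}\Lambda_0^2$. Hence also $|\E Q_2(\bar B)|\le CL^{2H-1}$.

\emph{Step 3: the contribution of the covariance.} We have $\E[\dot B^{\delta,j}_{s'}\dot B^{\delta,i}_s]=\mathbf 1_{i=j}\ddot S_\delta(s-s')$, where $S_\delta$ is an even mollification of $\frac12|u|^{2H}$. Since $\dot S_\delta(0)=0$ and $S_\delta(0)\to0$, two integrations by parts in $u=s-s'$ yield
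\[
\lim_{\delta\to0}\E Q_2(B^\delta)=\frac12\sum_i\int_0^{2L}ds'\int_0^\infty\partial_u^2\Bigl[\chi\Bigl(\frac{s'+u}L\Bigr)(V_i^{s'}V_i^{s'+u}f)(x)\Bigr]u^{2H}du .
\]
Put $G(\nu)=\frac12\Gamma(2H+1)(-\ii\nu)^{1-2H}$. Lemma \ref{lem.osc} shows that, uniformly in $s'$,
\[
\frac12\int_0^\infty\partial_u^2\Bigl[\chi\Bigl(\frac{s'+u}L\Bigr)(a+u\tilde a)e^{\ii\nu u}\Bigr]u^{2H}du
=\chi(s'/L)\bigl(aG(\nu)-\ii\tilde a\,\partial_\nu G(\nu)\bigr)+O(L^{-1}).
\]
We use this with $\nu=l\omega$. The remaining factor in \eqref{eq.four} is $e^{\ii(l+m)(\theta+\omega s')}$, and
\[
\int\chi(s'/L)e^{\ii(l+m)\omega s'}ds'=L\,\mathbf 1_{m=-l}+O(1).
\]
For $m=-l$ and $j=i$, the coefficients are
\[
a=\partial_I(l^2|c_{i,l}|^2\partial_If),\qquad\tilde a=\ii l^3|c_{i,l}|^2\,\partial_If\,\partial_I\omega .
\]
Therefore
\[
\lim_{\delta\to0}\E Q_2(B^\delta)=L\,\partial_I\Bigl(\sum_i\sum_{l\ne0}l^2|c_{i,l}|^2G(l\omega)\,\partial_If\Bigr)+O(1)=\frac L{2P}(Af')'+O(1).
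\]
In the last step we used $G(\nu)+G(-\nu)=c_H|\nu|^{1-2H}$ and $\partial_I=\omega\partial_h$.

Finally, $Q_0=L\beta f'/P+O(1)$ by periodicity. With \eqref{eq.split}, this proves the second assertion.
\end{proof}

\begin{proposition}\label{prop.mart}
As $\ve\searrow0$, the laws of $Y^\ve$ are tight in $C([0,\infty),\G')$. If $\tilde Y$ is a limit point and $f\in\cD$, then $f(\tilde Y_t)-\int_0^t\cL f(\tilde Y_s)\,ds$ is a martingale.
\end{proposition}

\begin{proof}
Take $L=\lceil\eta^{-1/(p+1)}\rceil$ and $n\ge p+1$, with $p$ as in Lemma \ref{lem.det}. Put
\[
\bar f_t=\frac1L\int\chi(s/L)f(x_{t+s})\,ds .
\]
Its time derivative is $\Delta_t/L$, where $\Delta_t$ is the smoothed increment on $[t,t+2L]$. Hence
\[
\E[\bar f_t\mid\cF_t]-\frac1L\int_0^t\E[\Delta_s\mid\cF_s]\,ds
\]
is a martingale.

The point $x_s$ is $\cF_s$-measurable, the increments of the noise are stationary, and $\E[N^p]\le CL$. So Lemmas \ref{lem.det} and \ref{lem.cond} give
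\[
\sup_{s\ge0}\E\Bigl|\frac{\E[\Delta_s\mid\cF_s]}{\eta^2L}-\cL f(x_s)\Bigr|
\le C\bigl(\eta L^p+\eta^{-1}L^{-n-1}+L^{-1}+L^{2H-2}\bigr)\longrightarrow0 .
\]

Next let $\Xi=\sup_{t\le T/\eta^2}|\bar f_t-f(x_t)|$. The maximum of $\|\bB\|_{[k,k+1]}$ over $O(\eta^{-2})$ values of $k$ has moments of logarithmic size. Thus \eqref{eq.osc} gives $\E[\Xi^2]\to0$. By Doob's inequality, $\sup_{t\le T/\eta^2}|\E[\bar f_t\mid\cF_t]-f(x_t)|\to0$ in $L^2$.

We have shown that, for every $T$,
\begin{equation}\label{eq.approx}
f(Y^\ve_t)-\int_0^t\cL f(Y^\ve_s)\,ds=M^\ve_t+U^\ve_t,\qquad\E\Bigl[\sup_{t\le T}|U^\ve_t|\Bigr]\to0,
\end{equation}
where $M^\ve$ is an $(\cF_{t/\eta^2})$-martingale.

Apply \eqref{eq.approx} to $f$ and $f^2$, and use $(b-a)^2=b^2-a^2-2a(b-a)$. For stopping times $\tau\le T$ and $\delta\le1$, this gives
\[
\E\bigl[(f(Y^\ve_{\tau+\delta})-f(Y^\ve_\tau))^2\bigr]\le C\delta+o(1).
\]
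Since $\G'$ is compact and $\cD$ is dense in $C(\G')$, Aldous' criterion holds for $Y^\ve$. The martingale property passes to the limit by \eqref{eq.approx}.
\end{proof}

\section{Slow motion across the separatrices}

Proposition \ref{prop.mart} does not say which edge a limit point enters after reaching a vertex. In this section we prove a regularity property that decides this. Put $\cK=\{F\le R+2\}$.

\subsection{Independent kicks inside fractional Brownian motion}

\begin{lemma}\label{lem.split}
There are $\ell>0$ and $\psi_1,\dots,\psi_q\in C_c^\infty((0,\ell),\R^d)$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For all $x\in\cK$, the derivative $\partial_z\Phi_\ell$ at $\lambda=\mu=0$, $z=0$ maps $\R^q$ onto $\R^2$.
\item[\rm(ii)] On a suitable probability space,
\[
B=B'+\psi^\zeta,\qquad\psi^\zeta_s=\sum_{k\ge0}\sum_{a=1}^q\zeta_{k,a}\psi_a(s-k\ell),
\]
where the $\zeta_k$ are independent standard Gaussian vectors in $\R^q$, independent of the process $B'$.
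\end{enumerate}
\end{lemma}

\begin{proof}
The derivative in the direction of a path $\psi$ is
\[
D\phi_\ell(x)\sum_i\int V_i^s(x)\,\dot\psi^i_s\,ds .
\]
Suppose a covector annihilates this sum of integrals for all $\psi\in C_c^\infty((0,\infty),\R^d)$. Then it is constant on each curve $s\mapsto V_i^s(x)$, so it is zero by {\bf (H3)}. Thus two paths suffice at $x$, and they also suffice near $x$. Compactness of $\cK$ gives (i).

Let $k$ be an $\R^d$-valued step function and $\zeta$ a finitely supported deterministic sequence. By \eqref{eq.spec} and the Cauchy--Schwarz inequality in Fourier space,
\[
\Bigl|\int k\cdot d\psi^\zeta\Bigr|^2\le C\,\Var\Bigl(\int k\cdot dB\Bigr)\int|\widehat{\psi^\zeta}(\xi)|^2|\xi|^{1+2H}d\xi .
\]
The last integral is at most $C\|\psi^\zeta\|^2_{H^2}\le C|\zeta|^2$, because different blocks have disjoint supports.

After multiplying all $\psi_a$ by a small constant, we therefore have $\Var\int k\cdot d\psi^\zeta\le\Var\int k\cdot dB$ for Gaussian $\zeta$. So the covariance of $B$ minus that of $\psi^\zeta$ is non-negative definite. Take for $B'$ an independent centred Gaussian process with this covariance.
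\end{proof}

We work with this realization, which does not change the law of $Y^\ve$. Let $\bB'$ be the translate of $\bB$ by the smooth path $-\psi^\zeta$. It is the limit of the drivers of the mollifications of $B'$, so it is a function of $B'$. On the $k$th block its norm is at most $C(\|\bB\|_{[k\ell,(k+1)\ell]}+|\zeta_k|)$.

Fix $T$ and put $k_T=\lceil T/(\ell\eta^2)\rceil$. The event
\[
\Omega_\eta=\bigl\{\|\bB'\|_{[k\ell,(k+1)\ell]}\le\eta^{-1/2}\text{ and }|\zeta_k|\le\eta^{-1/2}\text{ for }0\le k\le k_T\bigr\}
\]
has probability tending to one. Let $\PP'=\PP(\,\cdot\mid\Omega_\eta)$. Under $\PP'$, the vectors $\zeta_0,\dots,\zeta_{k_T}$ are still independent of each other and of $B'$. Each is a standard Gaussian vector conditioned to lie in the ball of radius $\eta^{-1/2}$.

Given $B'$, the sequence $(x_{k\ell})$ is thus a Markov chain:
\[
x_{(k+1)\ell}=\Phi^k(\eta\zeta_k,x_{k\ell}),\qquad
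\Phi^k(z,x)=\Phi_\ell(\eta^{1/2}\bB'_{k\ell+\cdot};\eta^{1/2},\eta^2,z,x).
\]
Let $\cP_k$ be its transition operator acting on densities, and define
\[
\cE_\eta(\rho)=\int_{\R^2}|\hat\rho(\xi)|^2\min(|\xi|^2,\eta^{-2})\,d\xi .
\]

\begin{lemma}\label{lem.energy}
For small $\eta$ the following hold $\PP'$-almost surely, with deterministic constants, for all $k\le k_T$.
\begin{enumerate}
\item[\rm(i)] For $x\in\cK$, the conditional law of $\Phi^k(\eta\zeta_k,x)$ given $B'$ has a density bounded by $C\eta^{-2}$.
\item[\rm(ii)] If $\rho\in L^2$ is non-negative and vanishes outside $\{F\le R+1\}$, then
\[
\|\cP_k\rho\|_2^2\le(1+C\eta^2)\|\rho\|_2^2-c\eta^2\cE_\eta(\rho).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We fix $B'$, and all expectations are over $\zeta=\zeta_k$. Let $\Psi^k(z,\cdot)$ be the inverse of $\Phi^k(z,\cdot)$. By Proposition \ref{prop.rde}, for $|z|\le\eta^{1/2}$ these maps are within $C\eta^{1/2}$ of $\phi_{-\ell}$ and $\phi_\ell$, respectively. At a point of $\cK$, the $z$-derivative of either map is within $C\eta^{1/2}$ of a linear map $J\colon\R^q\to\R^2$ that does not depend on $z$. By Lemma \ref{lem.split}(i), the two singular values of $J$ are bounded above and below, uniformly on $\cK$.

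Decompose $\zeta=(\zeta',\zeta'')\in(\ker J)^\perp\oplus\ker J$. For fixed $\zeta''$, the map $\zeta'\mapsto\eta^{-1}\Phi^k(\eta\zeta,x)$ is defined on a disc, and its derivative is close to the invertible map $J|_{(\ker J)^\perp}$. So it is injective, with Jacobian bounded above and below. This gives (i).

The same applies to $\zeta'\mapsto\eta^{-1}(\Psi^k(\eta\zeta,y)-\Psi^k(0,y))$ for $y\in\cK$. If $|\zeta''|\le1/2$, the image of $\{|\zeta'|\le1/2\}$ contains a disc of fixed radius $2c_1$ about the origin. Hence the law of $\Psi^k(\eta\zeta,y)$ has density at least $c\eta^{-2}$ on the disc $D_y$ of radius $2c_1\eta$ about $\Psi^k(0,y)$.

All Jacobians in the space variable are $1+O(\eta^2)$. So $\cP_k\rho(y)\le(1+C\eta^2)\,\E\rho(\Psi^k(\eta\zeta,y))$, and therefore
\[
\|\cP_k\rho\|_2^2\le(1+C\eta^2)\|\rho\|_2^2-\int\Var\rho(\Psi^k(\eta\zeta,y))\,dy .
\]
For $y\in\cK$, the variance is at least
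\[
c\eta^{-4}\iint_{D_y\times D_y}|\rho(x)-\rho(x')|^2dx\,dx' .
\]
Let $|x-x'|\le c_1\eta$, with one of the two points in $\{F\le R+1\}$. Then both points lie in $D_y$ whenever $|\Psi^k(0,y)-x|\le c_1\eta$. Such $y$ belong to $\cK$ and form a set of area at least $c\eta^2$. Thus the integral of the variance is at least
\[
c\eta^{-2}\int_{|z|\le c_1\eta}\|\rho(\cdot+z)-\rho\|_2^2\,dz .
\]
By Plancherel's theorem, this is at least $c\eta^2\cE_\eta(\rho)$.
\end{proof}

\subsection{Occupation densities of a limit point}

Let $\tilde Y$ be a limit point of $Y^\ve$. For all but countably many $r$, the first time $\tau_r$ at which $\tilde Y$ reaches the level $r$ is almost surely also the first time at which it exceeds $r$. We fix such an $r\in(R,R+1)$ and write $\tau=\tau_r$.

\begin{proposition}\label{prop.occ}
Let $0<t_1<t_2$, and let $Z$ be a continuous $[0,1]$-valued functional of the path on $[0,t_1]$. The measure
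\[
\nu=\E\Bigl[Z(\tilde Y)\int_{t_1\wedge\tau}^{t_2\wedge\tau}\delta_{\tilde Y_t}\,dt\Bigr]
\]
has the form $\rho P\,dh$. The function $\rho$ vanishes above the level $r$, is locally absolutely continuous inside the edges, and satisfies
\begin{equation}\label{eq.H1}
\sum_e\int_e(P\rho^2+A\rho'^2)\,dh<\infty .
\end{equation}
At each saddle vertex, $\rho$ has the same finite limit along all adjacent edges.
\end{proposition}

\begin{proof}
Take $T=t_2$ and $k_j=\lceil t_j/(\ell\eta^2)\rceil$. Let $D=\{F<r\}$, and let $\sigma$ be the first $k$ for which $x_{k\ell}\notin D$.

\emph{Step 1: Nash's argument.} For $k\ge1$, let $\rho_k$ be the density of $\PP'(x_{k\ell}\in\cdot\,,\ k<\sigma\mid B')$. Then $\rho_{k+1}=\mathbf 1_D\cP_k\rho_k$. Put $m_k=\|\rho_k\|_2^2$. Lemma \ref{lem.energy} gives $m_1\le C\eta^{-2}$, and then $m_k\le C\eta^{-2}$ for all $k\le k_T$.

Since $|\hat\rho_k|\le1$, splitting the Fourier integral at $|\xi|=a$ gives
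\[
m_k\le Ca^2+Ca^{-2}\cE_\eta(\rho_k),\qquad0<a\le\eta^{-1}.
\]
We may choose $a^2=cm_k$ with a small $c$. This yields $\cE_\eta(\rho_k)\ge cm_k^2$, and hence
\[
m_{k+1}\le(1+C\eta^2)m_k-c\eta^2m_k^2 .
\]
The sequence $n_k=(1+C\eta^2)^{-k}m_k$ therefore satisfies $1/n_{k+1}\ge1/n_k+c\eta^2$. It follows that $m_{k_1}\le C/t_1$ for small $\eta$.

\emph{Step 2: an $H^1$ bound.} For $k\ge k_1$, let $\rho^Z_k$ be the density of
\[
\E'\bigl[Z(Y^\ve)\mathbf 1_{k<\sigma}\,\delta_{x_{k\ell}}\mid B'\bigr].
\]
We have $0\le\rho^Z_{k_1}\le\rho_{k_1}$. Since $Z(Y^\ve)$ is a function of $B'$ and $\zeta_0,\dots,\zeta_{k_1-1}$, we also have $\rho^Z_{k+1}=\mathbf 1_D\cP_k\rho^Z_k$. Summing Lemma \ref{lem.energy}(ii) over $k$ gives
\[
\eta^2\sum_{k_1\le k<k_2}\bigl(\|\rho^Z_k\|_2^2+\cE_\eta(\rho^Z_k)\bigr)\le C/t_1 .
\]
By convexity, $\bar\rho^{\,\eta}=\ell\eta^2\sum_{k_1\le k<k_2}\E'\rho^Z_k$ satisfies $\|\bar\rho^{\,\eta}\|_2^2+\cE_\eta(\bar\rho^{\,\eta})\le C/t_1$.

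Along a further subsequence, $\bar\rho^{\,\eta}$ converges weakly in $L^2$ to some $\bar\rho$ supported in $\bar D$. By lower semicontinuity, $\int_{|\xi|\le a}|\xi|^2|\hat{\bar\rho}|^2d\xi\le C/t_1$ for every $a$. Hence $\bar\rho\in H^1(\R^2)$.

For $g\in C(\G')$ we have
\[
\int(g\circ\pi)\,\bar\rho^{\,\eta}\,dx=\E'\Bigl[Z(Y^\ve)\,\ell\eta^2\sum_{k_1\le k<k_2\wedge\sigma}g(Y^\ve_{k\ell\eta^2})\Bigr].
\]
By the choice of $r$, the pair $(Y^\ve,\ell\eta^2\sigma)$ converges in law to $(\tilde Y,\tau)$. Also $\PP(\Omega_\eta)\to1$. So the right hand side tends to $\int g\,d\nu$, that is, $\nu=\pi_*(\bar\rho\,dx)$.

\emph{Step 3: invariance.} Let $g\in C_c^1(\R^2)$. Under $\PP'$ we have $|\phi_\ell x_{k\ell}-x_{(k+1)\ell}|\le C\eta^{1/2}$. A telescoping sum therefore gives
\[
\int(g\circ\phi_\ell-g)\,\bar\rho^{\,\eta}\,dx=O(\eta^{1/2}).
\]
So $\bar\rho$ is invariant under $\phi_\ell$, and $\tilde\rho=\ell^{-1}\int_0^\ell\bar\rho\circ\phi_s\,ds$ is invariant under the whole flow. This function still belongs to $H^1(\R^2)$, and $\pi_*(\tilde\rho\,dx)=\nu$.

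Thus $\tilde\rho=\rho\circ\pi$ almost everywhere, for a function $\rho$ on the graph, and $\nu=\rho P\,dh$. Let $A_0(h)$ be the integral of $|\nabla F|$ with respect to arc length over the orbit. The coarea formula gives
\[
\|\tilde\rho\|_{H^1}^2=\sum_e\int_e(P\rho^2+A_0\rho'^2)\,dh .
\]
By Proposition \ref{prop.coef} we have $A\le CA_0$, which proves \eqref{eq.H1}.

\emph{Step 4: continuity.} Near a point of a separatrix, $h$ and the time along the flow are smooth coordinates. In them, $\tilde\rho$ is an $H^1$ function of $h$ alone, so it is continuous. Hence $\rho$ has the same finite limit along the two edges that border this separatrix.

Among the four sectors at a saddle point, neighbouring ones share a separatrix, so all four have a common limit. Two saddle points joined by a separatrix have the same common limit. The preimage of a vertex is connected, and the last assertion follows.
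\end{proof}

\section{Proof of main result}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Proposition \ref{prop.mart}, it suffices to identify an arbitrary limit point $\tilde Y$ up to the level $R$. Let $r,\tau,t_1,t_2,Z,\nu,\rho$ be as in Proposition \ref{prop.occ}. For a Lipschitz function $g$ on $\G'$, set
\[
\mathcal B(g)=\sum_e\int_e\Bigl(-\frac12Ag'\rho'+\beta g'\rho\Bigr)dh .
\]
By \eqref{eq.H1} and Proposition \ref{prop.coef}, both $A\rho'$ and $\beta\rho$ are integrable.

For $g\in\cD$, Proposition \ref{prop.mart}, optional stopping and integration by parts give
\begin{equation}\label{eq.weak}
\E\bigl[Z\bigl(g(\tilde Y_{t_2\wedge\tau})-g(\tilde Y_{t_1\wedge\tau})\bigr)\bigr]=\mathcal B(g).
\end{equation}
Every Lipschitz function $g$ is a uniform limit of functions $f_n\in\cD$ such that $f_n'\to g'$ boundedly and almost everywhere. So \eqref{eq.weak} holds for all Lipschitz $g$.

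Now let $g\in\Dom(\cL)$. On each edge,
\[
(Ag')'=2P\,\cL g-2(\beta/A)\,Ag' .
\]
Here $P$ is integrable and $\beta/A$ is bounded, so $Ag'$ has a finite limit at each end of the edge. At a saddle vertex $O$, we have $A\to\alpha_e(O)>0$, and so $g'$ has a finite limit there.

At an extremal vertex $O$, we have $A\asymp|h-F(O)|$. The limit of $Ag'$ must then be zero, since $g$ is bounded. As $P$ is bounded near $O$, it follows that $|Ag'|\le C|h-F(O)|$. In particular, $g$ is Lipschitz on $\G'$.

We integrate by parts on each edge in $\int\cL g\,d\nu=\sum_e\int_e(\frac12(Ag')'+\beta g')\rho\,dh$. There are three kinds of boundary terms.
\begin{itemize}
\item At a saddle vertex $O$, the continuity of $\rho$ shows that they add up to
\[
-\tfrac12\,\rho(O)\sum_{e\sim O}\alpha_e(O)D_eg(O),
\]
which is zero by \eqref{eq.glue}.
\item At an extremal vertex $O$, the term is bounded by $C|h-F(O)|\,|\rho(h)|$. This tends to zero along a sequence, because $\rho$ is integrable.
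\item Near the top of $\G'$, the function $\rho$ vanishes.
\end{itemize}
Hence $\int\cL g\,d\nu=\mathcal B(g)$. Together with \eqref{eq.weak}, this gives
\[
\E\Bigl[Z\Bigl(g(\tilde Y_{t_2\wedge\tau})-g(\tilde Y_{t_1\wedge\tau})-\int_{t_1\wedge\tau}^{t_2\wedge\tau}\cL g(\tilde Y_s)\,ds\Bigr)\Bigr]=0 .
\]
Since $Z$ and $0<t_1<t_2$ are arbitrary and the paths are continuous, the hypothesis of {\bf (U)} holds. Thus $\tilde Y$ and $Y$ have the same law up to the level $r$.

The diffusion $Y$ is non-degenerate near the level $R<r$, so stopping at $R$ is almost surely a continuous operation on its paths. This proves the first assertion. If $Y$ does not explode, then $\PP(\tau_R(Y)\le T)\to0$ as $R\to\infty$, and the second assertion follows from the first.
\end{proof}

\appendix

\section{An oscillatory integral}

The following lemma is classical; see \cite[Chapter 2]{erd}. We include a proof because we need the uniformity.

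\begin{lemma}\label{lem.osc}
Let $0\le a<3$ and $\nu_0>0$. For $L\ge1$, real $\nu$ with $|\nu|\ge\nu_0$, and $\kappa\in C^5([0,\infty))$ vanishing on $[2,\infty)$,
\[
\Bigl|\int_0^\infty\kappa(u/L)u^ae^{\ii\nu u}du-\kappa(0)\Gamma(a+1)(-\ii\nu)^{-a-1}\Bigr|\le\frac{C\|\kappa\|_{C^5}}L .
\]
\end{lemma}

\begin{proof}
By conjugation we may assume $\nu>0$. Put
\[
E_n(u)=\frac{(-1)^n}{(n-1)!}\int_u^{u+\ii\infty}(z-u)^{n-1}z^ae^{\ii\nu z}dz .
\]
Then $\dot E_1=u^ae^{\ii\nu u}$, $\dot E_{n+1}=E_n$ and $|E_n(u)|\le C(1+u)^a$. Moreover, $-E_1(0)=\Gamma(a+1)(-\ii\nu)^{-a-1}$.

Integrate by parts five times. The first boundary term is the main term, and the other four are $O(L^{-1})$. The remaining integral is $O(L^{a-4})$.
\end{proof}

\section{Frozen flow near the critical levels}

\begin{proposition}\label{prop.coef}
Assume {\bf (H1)} and {\bf (H3)}. On $\G'$ the following hold.
\begin{enumerate}
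\item[\rm(i)] $A$ is smooth and positive inside the edges.
\item[\rm(ii)] Along an edge $e$ at a saddle vertex $O$, we have $A\to\alpha_e(O)\in(0,\infty)$.
\item[\rm(iii)] Near an extremal vertex $O$, we have $A\asymp|h-F(O)|$ and $P\asymp1$.
\item[\rm(iv)] $P$ is integrable and bounded below, $\beta/A$ is bounded, and $A\le CA_0$, where $A_0$ is the integral of $|\nabla F|$ over the orbit with respect to arc length.
\end{enumerate}
\end{proposition}

\begin{proof}
Smoothness follows from \eqref{eq.A} in action-angle coordinates. Suppose that all $F_i$ are constant along a non-constant orbit through $x$. Since $V_iF=-vF_i$, we then have
\[
dF(x)V_i^s(x)=(V_iF)(\phi_sx)=0\qquad\text{for all }s\text{ and }i,
\]
which contradicts {\bf (H3)}. This gives (i). By \eqref{eq.spec}, it also gives $m(\gamma)>0$ for every separatrix. The integrand in \eqref{eq.mel} and its derivatives decay exponentially, so $m(\gamma)$ is finite.

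To prove (ii), put
\[
\square_uF_i=F_i\circ\phi_u-2F_i+F_i\circ\phi_{-u},\qquad k_H=\int_0^\infty16\sin^4(u/2)\,u^{2H-4}du .
\]
Parseval's identity gives
\begin{equation}\label{eq.besov}
A=\frac{c_H}{k_H}\sum_i\int_0^\infty u^{2H-4}\Bigl(\int_0^P|\square_uF_i|^2(\phi_sx)\,ds\Bigr)du .
\end{equation}
By \eqref{eq.spec}, the same formula gives $m(\gamma)$ if the inner integral is taken over the separatrix $\gamma$.

Both $|vF_i|$ and $|v(vF_i)|$ are bounded by $C|v|$, and the length $\int_0^P|v(\phi_sx)|\,ds$ of the orbit is bounded. Hence
\[
\int_0^P|\square_uF_i|(\phi_sx)\,ds\le C\min(u^2,u),\qquad|\square_uF_i|\le C\min(u^2,1).
\]
So the inner integral in \eqref{eq.besov} is at most $C\min(u^4,u)$, uniformly in the orbit. This is integrable against $u^{2H-4}$ because $0<H<1$.

For fixed $u$, the inner integral is the arc length integral of $|\square_uF_i|^2/|v|$ over the orbit. Since $|\square_uF_i|\le C_u|v|$, this function extends continuously by zero to the critical points. Its integral therefore converges to the sum of the integrals over the bordering separatrices. Dominated convergence proves (ii).

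For (iii), note that $Dv(O)$ generates an elliptic rotation. After rescaling by $|h-F(O)|^{-1/2}$, the orbits approach orbits of this linear flow, and $P$ tends to its period. By {\bf (H3)}, $dF_i(O)\neq0$ for some $i$. For this $i$ we have $|c_{i,1}|^2\ge c|h-F(O)|$, which is the lower bound. The upper bound follows from
\[
A\le C\sum_i\int_0^P|v(vF_i)|^2(\phi_sx)\,ds\le C|h-F(O)| .
\]

Finally, $\sum_e\int_eP\,dh$ is the area of $\{F\le R+1\}$. The period is continuous and positive inside the edges, and it tends to $\infty$ at the saddle vertices. The number $\beta$ is the flux of $V_0$ through the orbit. So it is bounded, and it is $O(|h-F(O)|)$ at an extremal vertex by the divergence theorem. The function $A_0$ has positive limits at the saddle vertices and is of order $|h-F(O)|$ at the extremal ones. With (i)--(iii), this proves (iv).
\end{proof}

\begin{thebibliography}{00}

\bibitem{bvr} F. Barret and M. von Renesse, Averaging principle for diffusion processes via Dirichlet forms, Potential Anal. 41 (2014), 1033--1063.

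\bibitem{bf} A. N. Borodin and M. I. Freidlin, Fast oscillating random perturbations of dynamical systems with conservation laws, Ann. Inst. H. Poincar\'e Probab. Statist. 31 (1995), 485--525.

\bibitem{dk} D. Dolgopyat and L. Koralov, Averaging of Hamiltonian flows with an ergodic component, Ann. Probab. 36 (2008), 1999--2049.

\bibitem{erd} A. Erd\'elyi, Asymptotic expansions, Dover, New York, 1956.

\bibitem{ek} S. N. Ethier and T. G. Kurtz, Markov processes: characterization and convergence, Wiley, New York, 1986.

\bibitem{fkr} A. Fannjiang, A. Kiselev and L. Ryzhik, Quenching of reaction by cellular flows, Geom. Funct. Anal. 16 (2006), 40--69.

\bibitem{fwe} M. Freidlin and M. Weber, Random perturbations of nonlinear oscillators, Ann. Probab. 26 (1998), 925--967.

\bibitem{fw93} M. I. Freidlin and A. D. Wentzell, Diffusion processes on graphs and the averaging principle, Ann. Probab. 21 (1993), 2215--2245.

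\bibitem{fw94} M. I. Freidlin and A. D. Wentzell, Random perturbations of Hamiltonian systems, Mem. Amer. Math. Soc. 109 (1994), no. 523.

\bibitem{fwbook} M. I. Freidlin and A. D. Wentzell, Random perturbations of dynamical systems, third edition, Springer, Heidelberg, 2012.

\bibitem{fs} M. Frey and E. Simiu, Noise-induced chaos and phase space flux, Phys. D 63 (1993), 321--340.

\bibitem{fh} P. Friz and M. Hairer, A course on rough paths, Springer, Cham, 2014.

\bibitem{fv} P. Friz and N. Victoir, Multidimensional stochastic processes as rough paths, Cambridge University Press, Cambridge, 2010.

\bibitem{hl1} M. Hairer and X.-M. Li, Averaging dynamics driven by fractional Brownian motion, Ann. Probab. 48 (2020), 1826--1860.

\bibitem{hl2} M. Hairer and X.-M. Li, Generating diffusions with fractional Brownian motion, Comm. Math. Phys. 396 (2022), 91--141.

\bibitem{ina} Y. Inahama, Averaging principle for slow-fast systems of rough differential equations via controlled paths, Tohoku Math. J. (2025).

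\bibitem{is} H. Ishii and P. E. Souganidis, A pde approach to small stochastic perturbations of Hamiltonian flows, J. Differential Equations 252 (2012), 1748--1775.

\bibitem{khas} R. Z. Khas'minski\u{\i}, On the principle of averaging the It\^o's stochastic differential equations, Kybernetika 4 (1968), 260--279.

\bibitem{ku} T. G. Kurtz, Semigroups of conditioned shifts and approximation of Markov processes, Ann. Probab. 3 (1975), 618--642.

\bibitem{ls} X.-M. Li and J. Sieber, Slow-fast systems with fractional environment and dynamics, arXiv:2012.01910.

\bibitem{nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958), 931--954.

\bibitem{pix} B. Pei, Y. Inahama and Y. Xu, Averaging principle for fast-slow system driven by mixed fractional Brownian rough path, J. Differential Equations 301 (2021), 202--235.

\bibitem{xu} W. Xu, Averaging principle and uniform large deviations for time-dependent slow-fast systems via Young-rough integration, Preprint (2026), arXiv:2611.16762.

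\bibitem{yan} S. Yan, Fast-oscillating random perturbations of Hamiltonian systems, arXiv preprint.

\bibitem{yx} X. Yang and Y. Xu, Central limit theorem for slow-fast system under mixed fractional Brownian motion, Preprint (2026), arXiv:2604.25336.

\bibitem{rsde} Averaging principle for slow-fast systems of rough stochastic differential equations, Preprint (2026), arXiv:2612.11088.

\end{thebibliography}
\end{document}
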